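\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym,amsfonts,amsthm}
\usepackage[english]{babel}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lem}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{fakt}[tw]{Fact}
\newtheorem{df}[tw]{Definition}

\newcommand{\Rz}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\w}{\omega}
\newcommand{\lm}{\lambda}
\newcommand{\sgn}{\operatorname{sgn}}

\numberwithin{equation}{section}

\begin{document}
\title{Non-affine isometries of F-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Mazur--Ulam theorem fails for F-spaces, which
answers a question going back to Banach. The counterexample is
locally bounded. For every $0<p<1$ there is a separable $p$-Banach
space with an equivalent translation-invariant metric, uniformly as
close to $\|x-y\|^p$ as we wish, which admits a non-affine
surjective isometry. The main tool is an estimate for compositions
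of a certain bi-Lipschitz map of a $C(K)$-space with reflections. It
comes from Schauder's fixed point theorem and does not depend on the
length of the composition. We also obtain an F-space with a
surjective isometry which is not even asymptotically affine.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct a complete metric linear space with a
surjective isometry that is not affine (Theorem \ref{main}). All
vector spaces are real, and $\Rz_+=[0,\infty)$. We need three
notions, the last of which is taken from G\'orak \cite{Gor}.

\begin{df}
\begin{itemize}
\item[(i)] An F-space is a vector space with a complete
translation-invariant metric for which scalar multiplication is
continuous.
\item[(ii)] Let $0<p\leq 1$. A $p$-norm is an absolutely
homogeneous function $\|\cdot\|$, positive away from $0$, with
$\|x+y\|^p\leq\|x\|^p+\|y\|^p$. A $p$-normed space carries the
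metric $\rho(x,y)=\|x-y\|^p$. It is a $p$-Banach space if $\rho$ is
complete.
\item[(iii)] Let $\mu:\Rz_+\to\Rz_+$ be non-decreasing. A bijection
$T$ between metric spaces is a $\mu$-isometry if both $T$ and
$T^{-1}$ send any two points at distance $t$ to points at distance
at most $\mu(t)$.
\end{itemize}
\end{df}

Mazur and Ulam \cite{MU} proved that surjective isometries between
normed spaces are affine. The question whether the same holds for
F-spaces goes back to Banach's book \cite[Remarks to Chapter
XI]{Ban}; see also \cite[Chapter IX]{RolBook} and \cite{Vest}. All
the earlier results that we know of are affirmative, under an
additional assumption either on the space or on the metric.

Let us recall them. Charzy\'nski \cite{Char} settled the
finite-dimensional case. Mankiewicz \cite{Man1,Man2} treated
arbitrary invariant metrics on certain locally convex spaces, such
as Montel spaces and spaces with a strong form of the Krein--Milman
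property. Beyond local convexity the basic result is due to Rolewicz
\cite{Rol}.

\begin{tw}[Rolewicz]\label{rolewicz}
Let $X$ and $Y$ be locally bounded F-spaces. Assume that in each of
them the function $t\mapsto d(tx,0)$ is concave on $\Rz_+$ for every
$x$. Then every surjective isometry from $X$ onto $Y$ is affine.
\end{tw}

\noindent In particular the Mazur--Ulam theorem holds in every
$p$-Banach space with the metric $\rho$. Further sufficient
conditions were found by Wobst \cite{Wob}, Vestfrid \cite{Vest} and
\.Zo\l dak \cite{Zol}. For example, it is enough that
\begin{equation}\label{doubling}
d(2x,0)\geq c\,d(x,0)\quad\textrm{for all $x$, with a constant $c>1$.}
\end{equation}
Other parts of the Banach space theory are known to break down for
$p<1$. Albiac, Ansorena and C\'uth \cite{AAC} have recently shown
this for Figiel's theorem on isometric embeddings. Their isometries
are not surjective.

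We also recall G\'orak's quantitative version of
V\"ais\"al\"a's proof \cite{Vai} of the Mazur--Ulam theorem.

\begin{tw}[G\'orak \cite{Gor}]\label{gorak}
Let $T$ be a $\mu$-isometry between normed spaces, where
$\mu(t)/2\leq\mu(t/2)$ for all $t$. Then for all $a,b$ and all
positive integers $n$
$$\Big\|T\Big(\frac{a+b}{2}\Big)-\frac{Ta+Tb}{2}\Big\|\leq
\mu^{\circ(2^{n+1}-1)}\Big(\frac{\|a-b\|}{2^{n+1}}\Big),$$
where $\mu^{\circ k}$ is the $k$-th iterate of $\mu$.
\end{tw}

\noindent The idea behind this theorem is to study $T$ together with
the maps obtained by composing $T$, $T^{-1}$ and the
\emph{reflections} $\Psi_zx=2z-x$, and to follow the distortion
which accumulates. Each step doubles the error in the midpoint, at
the price of replacing $\mu$ by $\mu\circ\mu$. Let us see what
happens if there is no price to pay, that is, if one function $\mu$
serves all the compositions. Part (i) below is G\'orak's argument in
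this situation. Part (ii) is a standard observation, and it reflects
the point of view of \cite{Man2}.

\begin{fakt}\label{group}
Let $X$ be a $p$-normed space and let $W$ be a group of bijections
of $X$ containing all reflections. Assume that all members of $W$
are $\mu$-isometries of $(X,\rho)$ for one and the same $\mu$.
\begin{itemize}
\item[(i)] For all $a,b\in X$ the number
$$\lm=\sup_{U\in W}\rho\Big(U\Big(\frac{a+b}{2}\Big),\frac{Ua+Ub}{2}\Big)$$
is finite and satisfies $2^p\lm\leq\mu(\lm)$.
\item[(ii)] The formula $d(x,y)=\sup_{S\in W}\rho(Sx,Sy)$ defines a
translation-invariant metric such that $\rho\leq d\leq\mu\circ\rho$,
and every member of $W$ is an isometry of $(X,d)$.
\end{itemize}
\end{fakt}

\begin{proof}
(i) Put $z=\frac{a+b}{2}$. The $p$-triangle inequality gives
$\lm\leq 2^{1-p}\mu(\rho(a,z))$. Take $U\in W$, and put
$z'=\frac{Ua+Ub}{2}$ and $S=\Psi_zU^{-1}\Psi_{z'}U$. Then $S\in W$
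fixes $a$ and $b$, so $\rho(Sz,z)\leq\lm$. Therefore
$$2^p\rho(Uz,z')=\rho(\Psi_{z'}Uz,Uz)\leq
\mu\big(\rho(U^{-1}\Psi_{z'}Uz,z)\big)=\mu\big(\rho(Sz,z)\big)\leq\mu(\lm).$$

(ii) The inequalities are clear, and so $d$ is a metric. It is
$W$-invariant because $W$ is a group. Every translation is a product
of two reflections, so it belongs to $W$.
\end{proof}

By (i), the group $W$ can contain a non-affine map only if
$\mu(t)\geq 2^pt$ at the scale of its error in the midpoint. This
still allows $\mu(t)\to0$ as $t\to0$, and by (ii) nothing more is
needed for a counterexample. We shall form the group generated by
the reflections and a suitable bi-Lipschitz map, and then choose a $p$-norm
in which the distortion stops accumulating. The outcome is as
follows.

\begin{tw}\label{main}
Let $0<p<1$. There are a separable $p$-Banach space $(X,\|\cdot\|)$,
a translation-invariant metric $d$ on $X$ and a surjective isometry
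$T$ of $(X,d)$ with the following properties.
\begin{itemize}
\item[(i)] For all $x,y\in X$
$$\|x-y\|^p\leq d(x,y)\leq\|x-y\|^p+\min\big\{1,\,3\|x-y\|^{p(1-p)}\big\}.$$
In particular $(X,d)$ is a locally bounded F-space.
\item[(ii)] $d(tx,0)\leq d(x,0)$ for all $x\in X$ and $|t|\leq1$.
\item[(iii)] There is $e\in X$ with $d(e,0)=1$ such that $T0=0$,
$Te=e$ and
$$\Big\|T\Big(\frac{e}{2}\Big)-\frac{e}{2}\Big\|^p\geq\frac{1}{16}.$$
In particular $T$ is not affine.
\end{itemize}
\end{tw}

Thus the Mazur--Ulam theorem is false for F-spaces, and concavity
cannot be dropped from Theorem \ref{rolewicz}. By (ii), condition
(\ref{doubling}) with $c=1$ is not sufficient either.

The main step is taken in Section 2, where we express the
distortion by an exact formula and combine it with a fixed
point argument. Section 3 contains the proof of Theorem \ref{main}
and two corollaries. Apart from standard facts, the only result used
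without proof is Schauder's theorem \cite{Sch}: \emph{every
continuous self-map of a non-empty compact convex subset of a Banach
space has a fixed point}.

\section{Compositions of a $\mu$-isometry with reflections}

We shall use a map which applies all small periodic perturbations of
the identity of $\Rz$ simultaneously. Let
$$K=\Big\{\w\in C[0,\tfrac12]:\ \w(0)=0,\ |\w(s)-\w(t)|\leq\tfrac12|s-t|
\textrm{ for all }s,t\Big\}.$$
By the Arzel\`a--Ascoli theorem, $K$ is a compact convex subset of
$C[0,\frac12]$. Every $\w\in K$ is the indefinite integral of its
derivative $\w'$, and $|\w'|\leq\frac12$ almost everywhere.

Write $\langle s\rangle=\operatorname{dist}(s,\Z)$, and for
$\w\in K$ put
$$h_\w(s)=s+\w(\langle s\rangle),\qquad s\in\Rz.$$
For $s<t$ we have
$$\tfrac12(t-s)\leq h_\w(t)-h_\w(s)\leq\tfrac32(t-s).$$
So $h_\w$ is an increasing homeomorphism of $\Rz$. Moreover
$h_\w(0)=0$ and $h_\w(s+1)=h_\w(s)+1$. For $\w,\eta\in K$ and
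$s\in\Rz$ we have $|h_\w(s)-h_\eta(s)|\leq\|\w-\eta\|_\infty$, and
consequently
$$|h_\w^{-1}(s)-h_\eta^{-1}(s)|\leq
2\,|s-h_\w(h_\eta^{-1}(s))|\leq2\|\w-\eta\|_\infty.$$
Hence $h_\w(s)$ and $h_\w^{-1}(s)$ are jointly continuous in
$(\w,s)$.

Let $E=C(K)$ and let $e\in E$ be the constant function $1$. Absolute
values, maxima, minima and inequalities in $E$ are understood
pointwise. Define
\begin{equation}\label{defT}
(Tx)(\w)=h_\w(x(\w)),\qquad x\in E,\ \w\in K.
\end{equation}
By the above, $T$ is a bijection of $E$. In the supremum norm it is
a $\mu$-isometry for $\mu(t)=2t$. From now on $W$ denotes the group
generated by $T$ and all the reflections $\Psi_z$, $z\in E$.

Every $S\in W$ acts pointwise: $(Sx)(\w)=S_\w(x(\w))$, where $S_\w$
is a homeomorphism of $\Rz$. Either $S_\w$ is increasing and
$S_\w(s+1)=S_\w(s)+1$ for all $s$, or it is decreasing and
$S_\w(s+1)=S_\w(s)-1$ for all $s$. Indeed, the generators have this
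form, and it is preserved by products and inverses. We record two
consequences, valid for all $S\in W$ and $x,y,u,v\in E$.
\begin{itemize}
\item[(A)] If $x(\w)$ and $y(\w)$ both lie between $u(\w)$ and
$v(\w)$, then
$$|Sx-Sy|(\w)\leq|Su-Sv|(\w).$$
\item[(B)] $|Sx-Sy|\leq\lceil|x-y|\rceil$, where $\lceil t\rceil$ is
the least integer not less than $t$. Also $|Se-S0|=e$.
\end{itemize}
Periodicity is used only to obtain (B). This device is familiar from
the study of maps preserving the unit distance, cf.\ \cite{RS}.

For a word in which $T^{\pm1}$ occurs $k$ times, the obvious bound
on the distortion is $\mu^{\circ k}(t)=2^kt$. The next lemma
computes the distortion exactly.

\begin{lem}\label{formula}
For every $S\in W$ and $x,y\in E$ there is a continuous map
$\w\mapsto F_\w$ from $K$ to $L_1[0,\frac12]$ such that each $F_\w$
is integer-valued and
\begin{equation}\label{exact}
|Sx-Sy|(\w)=|x-y|(\w)+\int_0^{1/2}F_\w(s)\,\w'(s)\,\mathrm{d}s
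\qquad\textrm{for all }\w\in K.
\end{equation}
\end{lem}

\begin{proof}
We construct a suitable map $F=F^{S,x,y}$ by induction on the length
of a word representing $S$. If $S$ is a reflection, take $F=0$.

Let $S=T$. Put $m=\min(x,y)$ and $M=\max(x,y)$, so that $m,M\in E$.
Since $h_\w$ is increasing,
$$|Tx-Ty|(\w)=|x-y|(\w)+\w(\langle M(\w)\rangle)-\w(\langle m(\w)\rangle).$$
Thus (\ref{exact}) holds with the difference of indicator functions
$$F^{T,x,y}_\w=\chi_{[0,\langle M(\w)\rangle]}-\chi_{[0,\langle m(\w)\rangle]}.$$
This is a continuous $L_1$-valued function of $\w$, because $m$ and
$M$ are continuous.

For the inverse of $T$ and for products it remains to put
$$F^{T^{-1},x,y}=-F^{T,\,T^{-1}x,\,T^{-1}y},\qquad
F^{S_2S_1,x,y}=F^{S_1,x,y}+F^{S_2,\,S_1x,\,S_1y}.\qedhere$$
\end{proof}

Formula (\ref{exact}) suggests a way of preventing expansion. We
should evaluate at a point $\w$ whose derivative has the sign
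opposite to that of $F_\w$. Since $F_\w$ itself depends on $\w$,
this is a fixed point problem. Its solution is the main result of
this section.

\begin{tw}\label{fixed}
Let $S_1,\ldots,S_k\in W$ and $x_1,y_1,\ldots,x_k,y_k\in E$. For
every $\w_0\in K$ there is $\w\in K$ such that
$$\sum_{i=1}^k|S_ix_i-S_iy_i|(\w)+\frac12\|\w-\w_0\|_\infty\leq
\sum_{i=1}^k|x_i-y_i|(\w).$$
\end{tw}

\begin{proof}
Let $F$ be the sum of the $k$ maps given by Lemma \ref{formula}. It
is continuous, each $F_\w$ is integer-valued, and for all $\w\in K$
\begin{equation}\label{sum}
\sum_{i=1}^k|S_ix_i-S_iy_i|(\w)=\sum_{i=1}^k|x_i-y_i|(\w)
+\int_0^{1/2}F_\w(s)\,\w'(s)\,\mathrm{d}s.
\end{equation}
For $\w\in K$ define $\psi_\w\in L_\infty[0,\frac12]$ by
$$\psi_\w(s)=
\begin{cases}
\w_0'(s) & \textrm{if } F_\w(s)=0,\\
-\frac12\sgn F_\w(s) & \textrm{if } F_\w(s)\neq0,
\end{cases}$$
and put
$$(\Theta\w)(t)=\int_0^t\psi_\w(s)\,\mathrm{d}s,\qquad 0\leq t\leq\tfrac12.$$
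Since $|\psi_\w|\leq\frac12$ almost everywhere, $\Theta$ maps $K$
into $K$.

We check that $\Theta$ is continuous. Let $\w,\eta\in K$. Where
$F_\w=F_\eta$ we have $\psi_\w=\psi_\eta$. Elsewhere
$|\psi_\w-\psi_\eta|\leq1\leq|F_\w-F_\eta|$, because the values of
$F_\w$ and $F_\eta$ are integers. Hence
$$\|\Theta\w-\Theta\eta\|_\infty\leq\|\psi_\w-\psi_\eta\|_1\leq\|F_\w-F_\eta\|_1.$$

By Schauder's theorem there is $\w\in K$ with $\Theta\w=\w$, that
is, $\w'=\psi_\w$ almost everywhere. For this $\w$ we have
\begin{equation}\label{gain}
\int_0^{1/2}F_\w(s)\,\w'(s)\,\mathrm{d}s=-\frac12\|F_\w\|_1.
\end{equation}
Furthermore $\w'=\w_0'$ where $F_\w=0$, while
$|\w'-\w_0'|\leq1\leq|F_\w|$ elsewhere. Since $\w(0)=\w_0(0)$, this
gives
\begin{equation}\label{move}
\|\w-\w_0\|_\infty\leq\|\w'-\w_0'\|_1\leq\|F_\w\|_1.
\end{equation}
The theorem follows from (\ref{sum}), (\ref{gain}) and (\ref{move}).
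\end{proof}

\section{Applications}

Theorem \ref{fixed} says that small differences cannot be expanded
on a whole ball of $K$, however long the compositions are. This
allows us to declare the sets on which they are expanded to be
small, without making the open sets negligible.

\begin{df}
For $A\subset K$ let
$$\nu(A)=\inf\sum_{i=1}^k\|x_i-y_i\|_\infty,$$
where the infimum is taken over all finite families $S_i\in W$,
$x_i,y_i\in E$ such that $\sum_{i=1}^k|S_ix_i-S_iy_i|\geq1$ on $A$.
\end{df}

\noindent We abbreviate $\nu(\{\w\in K:|v(\w)|>s\})$ to
$\nu(|v|>s)$.

\begin{lem}\label{submeasure}
\begin{itemize}
\item[(i)] The function $\nu$ is monotone and finitely subadditive,
$\nu(\emptyset)=0$ and $\nu(K)=1$.
\item[(ii)] If $\w_0\in K$, $r>0$ and
$A\supset\{\w\in K:\|\w-\w_0\|_\infty<r\}$, then
$\nu(A)\geq\min\{1,r/2\}$.
\item[(iii)] For all $S\in W$, $x,y\in E$, $0<s\leq1$ and $\tau>0$
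$$\nu(|Sx-Sy|>s)\leq\nu(|x-y|>\tau)+\frac{2\tau}{s}.$$
\end{itemize}
\end{lem}

\begin{proof}
We begin with (ii). Suppose that a family as in the definition of
$\nu(A)$ satisfies
$\sigma=\sum_i\|x_i-y_i\|_\infty<\min\{1,r/2\}$. Theorem \ref{fixed}
provides $\w\in K$ with
$$\|\w-\w_0\|_\infty\leq2\sigma<r\qquad\textrm{and}\qquad
\sum_i|S_ix_i-S_iy_i|(\w)\leq\sigma<1.$$
The first inequality shows that $\w\in A$, which contradicts the
second.

(i) Monotonicity and $\nu(\emptyset)=0$ are clear, and subadditivity
follows by joining two families. The identity map and the pair $e,0$
give $\nu(K)\leq1$. The reverse inequality is (ii) with $r=2$.

(iii) Put $u=\min(x,y)$ and $c=|S(u+\tau e)-Su|$. If
$|x-y|(\w)\leq\tau$, then $x(\w)$ and $y(\w)$ lie in
$[u(\w),u(\w)+\tau]$, so $|Sx-Sy|(\w)\leq c(\w)$ by (A). Hence
$$\{|Sx-Sy|>s\}\subset\{|x-y|>\tau\}\cup\{c>s\}.$$
Let $k=\lceil1/s\rceil$, so that $k\leq2/s$. Then $kc\geq1$ on
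$\{c>s\}$. Using $k$ copies of the triple $S,\,u+\tau e,\,u$ in the
definition of $\nu$, we get $\nu(c>s)\leq k\tau\leq2\tau/s$.
\end{proof}

Fix $0<p<1$ and put $q=p/(1-p)$. We equip $E$ with the weak
$L_q$-norm associated with $\nu$, which we write as
\begin{equation}\label{norm}
\|v\|^p=\sup_{s>0}\,s^p\,\nu(|v|>s)^{1-p}.
\end{equation}
Function spaces built on submeasures in this manner are a known
source of examples; see Kalton \cite{Kal}. Directly from
(\ref{norm}) we get
\begin{equation}\label{cheb}
\nu(|v|>s)\leq\big(\|v\|/s\big)^q\qquad\textrm{for all }s>0.
\end{equation}

\begin{lem}\label{pnorm}
The function $\|\cdot\|$ is a $p$-norm on $E$. Moreover $\|e\|=1$,
$\|v\|\leq\|v\|_\infty$, and $|u|\leq|v|$ implies $\|u\|\leq\|v\|$.
\end{lem}

\begin{proof}
Absolute homogeneity and the last three assertions follow from
(\ref{norm}) and Lemma \ref{submeasure}(i). If $v\neq0$, then for
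some $s>0$ the set $\{|v|>s\}$ is non-empty and open in $K$. By
Lemma \ref{submeasure}(ii) we get $\|v\|>0$.

Now let $u,v\neq0$. Put $\alpha=\|u\|^p$, $\beta=\|v\|^p$ and
$\theta=\alpha/(\alpha+\beta)$. As $q/p=q+1$, we have
$\|u\|^q=\alpha^{q+1}$ and $\|v\|^q=\beta^{q+1}$. By subadditivity
and (\ref{cheb}),
\begin{align*}
\nu(|u+v|>s)&\leq\nu(|u|>\theta s)+\nu(|v|>(1-\theta)s)\\
&\leq\frac{\alpha^{q+1}}{\theta^qs^q}+\frac{\beta^{q+1}}{(1-\theta)^qs^q}
=\frac{(\alpha+\beta)^{q+1}}{s^q}.
\end{align*}
Since $(q+1)(1-p)=1$ and $q(1-p)=p$, it follows that
$\|u+v\|^p\leq\alpha+\beta$.
\end{proof}

In this $p$-norm a single function controls all the compositions.

\begin{lem}\label{uniform}
Every $S\in W$ is a $\mu$-isometry of $(E,\rho)$, where
$\rho(x,y)=\|x-y\|^p$ and
\begin{equation}\label{mu}
\mu(t)=t+\min\{1,\,3t^{1-p}\}.
\end{equation}
\end{lem}

\begin{proof}
Since $W$ is a group, it is enough to prove that
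$\|w\|^p\leq\mu(t)$, where $x\neq y$, $v=x-y$, $w=Sx-Sy$ and
$t=\|v\|^p$. By (B) we have $|w|\leq|v|+e$, so $\|w\|^p\leq t+1$ by
Lemma \ref{pnorm}. This settles the case $t\geq1$. For $t<1$ it
remains to show that
\begin{equation}\label{goal}
s^p\,\nu(|w|>s)^{1-p}\leq3t^{1-p}\qquad\textrm{for all }s>0.
\end{equation}

Let $s\geq1$. If $|w(\w)|>s$, then $\lceil|v(\w)|\rceil>s$ by (B),
and so $|v(\w)|>\lfloor s\rfloor>s/2$. Therefore
$$s^p\,\nu(|w|>s)^{1-p}\leq2^p\Big(\frac s2\Big)^p\nu\Big(|v|>\frac s2\Big)^{1-p}
\leq2^pt\leq3t^{1-p}.$$

Let $0<s<1$, and put $\tau=ts^{1-p}$. By (\ref{cheb}),
$$\nu(|v|>\tau)\leq\Big(\frac{\|v\|}{s}\Big)^{(1-p)q}=\frac{t}{s^p}.$$
As $2\tau/s=2t/s^p$, Lemma \ref{submeasure}(iii) gives
$\nu(|w|>s)\leq3t/s^p$. Hence
$$s^p\,\nu(|w|>s)^{1-p}\leq(3t)^{1-p}s^{p^2}\leq3t^{1-p}.$$
This proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{uniform} and Fact \ref{group}(ii),
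$$d(x,y)=\sup_{S\in W}\|Sx-Sy\|^p$$
is a translation-invariant metric on $E$ for which all members of
$W$ are isometries. It satisfies $\rho\leq d\leq\mu\circ\rho$ with
$\mu$ given by (\ref{mu}), which is the inequality in (i).

Let $x\in E$ and $0\leq t\leq1$. By (A) we have
$|S(tx)-S0|\leq|Sx-S0|$ for every $S\in W$, so $d(tx,0)\leq d(x,0)$
by Lemma \ref{pnorm}. Also $d(-x,0)=d(x,0)$, since $\Psi_0\in W$.
Thus (ii) holds on $E$.

Next we prove (iii) for the map $T$ defined in (\ref{defT}). By (B),
$d(e,0)=\|e\|^p=1$. We have $T0=0$ and $Te=e$, because $h_\w$ fixes
$0$ and $1$. The function $v=T(e/2)-e/2$ is given by
$$v(\w)=\w(\tfrac12).$$
Take $\w_0(s)=s/2$, so that $v(\w_0)=\frac14$. Then $v(\w)>\frac18$
whenever $\|\w-\w_0\|_\infty<\frac18$. By Lemma \ref{submeasure}(ii)
we get $\nu(|v|>\frac18)\geq\frac1{16}$, and therefore
$$\|v\|^p\geq\Big(\frac18\Big)^p\Big(\frac1{16}\Big)^{1-p}\geq\frac1{16}.$$

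Finally let $X$ be the completion of $(E,\|\cdot\|)$. It is a
$p$-Banach space. It is separable, because $C(K)$ is separable in
the supremum norm and $\|\cdot\|\leq\|\cdot\|_\infty$. The function
$\mu$ is continuous and $\mu(0)=0$, so $d$ and $\rho$ are uniformly
equivalent on $E$. Hence $d$ extends to a metric on $X$, and $(X,d)$
is the completion of $(E,d)$. Translation invariance, (i) and (ii)
pass to $X$ by continuity. The surjective isometry $T$ of $(E,d)$
extends to a surjective isometry of $(X,d)$, and (iii) is
unaffected.
\end{proof}

The metric in Theorem \ref{main} is a bounded perturbation of the
metric $\rho$, for which the Mazur--Ulam theorem is true. Combining
the example with the reflection argument, we can determine how much
of that theorem survives such a perturbation, up to a constant
depending on $p$.

\begin{wn}\label{sharp}
Let $0<p<1$ and $L>0$. Let $X$ be a $p$-Banach space and let $d$ be
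a translation-invariant metric on $X$ with $\rho\leq d\leq\rho+L$.
Then every surjective isometry $T$ of $(X,d)$ satisfies
$$\Big\|T\Big(\frac{a+b}{2}\Big)-\frac{Ta+Tb}{2}\Big\|^p\leq\frac{L}{2^p-1}
\qquad\textrm{for all }a,b\in X.$$
There are $X$, $d$, $T$, $a$, $b$ as above, with $d$ inducing the
topology of $X$, for which the left-hand side is at least $L/16$.
\end{wn}

\begin{proof}
Every reflection is an isometry of $(X,d)$, since translation by
$x+y-2z$ carries the pair $(\Psi_zx,\Psi_zy)$ to $(y,x)$. Every
surjective isometry of $(X,d)$ is a $\mu$-isometry of $(X,\rho)$ for
$\mu(t)=t+L$. Applying Fact \ref{group}(i) to the group of all these
isometries, we get $2^p\lm\leq\lm+L$, which is the first assertion.
For the second, take the example from Theorem \ref{main}, multiply
$d$ by $L$ and $\|\cdot\|$ by $L^{1/p}$, and put $a=0$, $b=e$.
\end{proof}

In Banach spaces even an approximate isometry is close to an affine
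map. Gevirtz \cite{Gev} obtained a bounded error for
$\mu(t)=t+L$, and Lindenstrauss and Szankowski \cite{LS} obtained an
error $o(\|x\|)$ for a much wider class of functions $\mu$. In
general F-spaces the weaker of these conclusions fails already for
exact isometries.

\begin{wn}\label{asymptotic}
There are a separable F-space $(Y,D)$ and a surjective isometry $U$
of $Y$ such that no affine map $A:Y\to Y$ satisfies
$$D(Uy,Ay)=o(D(y,0))\qquad\textrm{as }D(y,0)\to\infty.$$
\end{wn}

\begin{proof}
Take $X$, $d$, $T$ and $e$ from Theorem \ref{main}. Let $Y$ consist
of the sequences $y=(y_j)$ in $X$ with $\sum_jd(y_j,0)<\infty$, and
put $D(y,y')=\sum_jd(y_j,y_j')$. This is a complete separable
translation-invariant metric. By Theorem \ref{main}(ii) we have
$D(ty,0)\leq D(y,0)$ for $|t|\leq1$, and $D(ty,0)\to0$ as $t\to0$ by
dominated convergence. So $Y$ is an F-space. Since $T0=0$, the
formula $Uy=(Ty_j)$ defines a surjective isometry of $Y$.

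Let $b_n=(e,\ldots,e,0,0,\ldots)$, with $n$ copies of $e$. Then
$$Ub_n=b_n,\qquad D(b_n,0)=n,\qquad \frac n2\leq D\Big(\frac{b_n}{2},0\Big)\leq n.$$
If $A$ is affine and $R=U-A$, then
$$U\Big(\frac{b_n}{2}\Big)-\frac{b_n}{2}
=R\Big(\frac{b_n}{2}\Big)-\frac12R(b_n)-\frac12R(0).$$
Together with Theorem \ref{main}(iii) and $d\geq\rho$, this gives
$$\frac{n}{16}\leq D\Big(R\Big(\frac{b_n}{2}\Big),0\Big)+D(R(b_n),0)+D(R(0),0).$$
The asymptotic relation in the statement would make the right-hand
side $o(n)$.
\end{proof}

\section{Final remarks}

Our construction works for every $p<1$, but it says nothing about
$p=1$. We do not know whether a Banach space, or a locally convex
F-space, can carry an equivalent translation-invariant metric with a
non-affine surjective isometry. The H\"older exponent $1-p$ in
(\ref{mu}) tends to $0$ as $p\to1$. Moreover, the proof of Theorem
\ref{fixed} depends on the values of $F_\w$ being integers, and this
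is lost if sums are replaced by convex combinations.

A second question concerns the behaviour of $\mu$ near zero. By Fact
\ref{group}(i), a group of $\mu$-isometries of $(X,\rho)$ which
contains the reflections consists of affine maps when $\mu(t)=Ct$
with $C<2^p$. By Lemma \ref{uniform} this is no longer so when
$\mu(t)$ is of order $t^{1-p}$ near zero. The case $\mu(t)=Ct$ with
$C\geq2^p$ is left open. Equivalently, we do not know whether the
metric $d$ in Theorem \ref{main} can be chosen Lipschitz equivalent
to $\rho$.

Finally, the isometries constructed here map a space onto itself. It
would be interesting to find two F-spaces which are isometric but
not linearly isomorphic. The corresponding phenomenon for Lipschitz
isomorphisms of separable quasi-Banach spaces was discovered by
Albiac and Kalton \cite{AK}.

\end{document}
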